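# Spiral waves for three strongly competing species: existence in the plane and stability in the disc

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct rigidly rotating spiral waves of full amplitude for the three-species Lotka–Volterra system with logistic growth and strong, weakly asymmetric cyclic competition. They exist in the whole plane and in discs with Neumann conditions, both for large finite competition and in the segregated limit. We determine their angular speed to leading order. For an unbounded open set of rescaled radii, the segregated spiral is nonlinearly stable under perturbations that need not have any symmetry. Hence strong competition does not force convergence to equilibrium, even in a convex domain and for open sets of coefficients and initial data.

## 1. Introduction

Consider the system
$$Hu_i=f(u_i)-\beta u_i\sum_{j\ne i}a_{ij}u_j,\qquad H=\partial_t-\Delta,\quad f(u)=u(1-u),\quad i\in\mathbb Z_3,\tag{1.1}$$
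in $\mathbb R^2$, or in a disc with Neumann conditions. Put $\hat u_i=u_i-\sum_{j\ne i}\frac{a_{ij}}{a_{ji}}u_j$. Nonnegative solutions satisfy
$$Hu_i\le f(u_i),\qquad H\hat u_i\ge f(u_i)-\sum_{j\ne i}\frac{a_{ij}}{a_{ji}}f(u_j).\tag{1.2}$$
A *solution with $\beta=\infty$* is a locally Lipschitz $u\ge0$ that satisfies (1.2) weakly and has $u_iu_j=0$ for $i\neq j$. The cyclic matrix $a^\lambda$ has entries $a_{i,i+1}=1$ and $a_{i+1,i}=\lambda$.

### Previous results

Rotating spirals were observed numerically by Ei, Ikota and Mimura [6] and by Murakawa and Ninomiya [12]. The rigorous results are as follows.

- Dancer, Wang and Zhang [4] proved convergence to equilibrium for strong symmetric competition, under additional hypotheses, and for the limit problem on an interval. This bears on questions of Dancer and Ni about the long-time dynamics of (1.1); see [15].
- Spadaro, Verzini and Zilio [15] found rotating waves with a selected speed for $\beta=\infty$ on the circle.
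- Terracini, Verzini and Zilio [16] described stationary spiralling junctions. With Salort [13], they constructed planar rotating spirals for $\beta=\infty$ and *linear* $f$. They note that simulations with logistic $f$ suggest stability at a specific angular velocity, and they leave stability open.
- Li and Terracini [10] obtained rotating waves of (1.1) in a disc, either with rotating Dirichlet data or by local bifurcation from the constant state. The latter have small amplitude and are unstable. Their recent constructions near segregated profiles [11] are stationary, and one-dimensional or radial.

For general reaction–diffusion systems, Sandstede and Scheel [14, §12] record that planar spiral waves had been proved to exist only for the complex Ginzburg–Landau equation and near a Hopf bifurcation.

### New results

Let $\varepsilon$ be the speed of a flat segregated front. We show below that
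$$\varepsilon\sim\frac{5(\lambda-1)}{18-4\sqrt3}\qquad\text{as }\lambda\downarrow1.$$
For each $\rho\in(0,\infty]$, Lemma 3.1 gives a curve $\Gamma_\rho$ issuing from the origin that rotates with angular speed $\Omega(\rho)>0$ under the law "normal velocity $=1-$ curvature". If $\rho<\infty$, it meets $\partial B_\rho$ orthogonally. The curve $\Gamma_\infty$ is the Burton–Cabrera–Frank spiral [1], for which numerically $\Omega(\infty)\approx0.331$. Put $R=\rho/\varepsilon$, with $B_\infty=\mathbb R^2$.

**Theorem A (existence and speed).** Fix $\rho\in(0,\infty]$. Let $\lambda>1$ be close enough to $1$, and let $a=a^\lambda$. There is $\beta_0$ such that, for every $\beta\in[\beta_0,\infty]$, system (1.1) has a bounded nonnegative solution in $B_R$ of the form
$$u_i=U(r,\theta-\omega t-2\pi i/3),\qquad \omega=(\Omega(\rho)+o(1))\,\varepsilon^2\quad(\lambda\downarrow1).$$
There is a curve $\Gamma=\{\theta=\gamma(r)\}$, with $\varepsilon\Gamma\to\Gamma_\rho$ in $C^1_{\rm loc}$, for which the following hold.

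1. Let $S=\{0<\theta-\gamma(r)<2\pi/3\}$, and let $Q_0$ solve $Q_0''+f(Q_0)=0$, $Q_0(0)=0$, $Q_0(\infty)=1$. Then
$$|U(x)-Q_0(\operatorname{dist}(x,B_R\setminus S))|\le Ce^{-c|x|}+\varepsilon^{4/5}.$$
2. If $\rho=\infty$, the arms have nearly constant spacing. For $\varepsilon r\ge C$,
$$\gamma'(r)=-\frac\omega\varepsilon\Big(1+O\big(\varepsilon^{1/2}+(\varepsilon r)^{-1}\big)\Big).$$
3. If $\beta=\infty$, the free boundary consists of exactly three curves, which meet only at the origin. There they have the form $\theta=\text{const}-\pi^{-1}\log\lambda\,\log r+o(1)$.

Let $u^*$ be the profile for $\beta=\infty$, and let $u^*_\Theta$ be its rotation by the angle $\Theta$.

**Theorem B (stability).** There is an unbounded open set $\mathcal R\subset(0,\infty)$ with the following property. Let $\rho\in\mathcal R$, and let $\lambda>1$ be close enough to $1$. Then there are $C,c,d_0>0$ such that, for every $\eta>0$, the following holds whenever $\beta<\infty$ is large enough and $|a-a^\lambda|$ is small enough.

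If $u(0)\ge0$ is continuous and $d=\min_\Theta\|u(0)-u^*_\Theta\|_\infty\le d_0$, then there is a Lipschitz function $\Theta(t)$ such that the solution of (1.1) in $B_R$ satisfies
$$\|u(t)-u^*_{\Theta(t)}\|_\infty+|\Theta'(t)-\omega|\le C\sqrt d\,e^{-ct}+\eta\qquad\text{for a.e. }t\ge0.$$

Neither $a$ nor $u(0)$ needs any symmetry. So there are open sets of matrices and of initial data, independent of $\beta$, for which the three species rotate forever whenever $\beta$ is large. These matrices can be arbitrarily close to a symmetric one. For $a=a^\lambda$, letting $\eta\to0$ shows that every limit of such solutions as $\beta\to\infty$ converges exponentially to a rotating copy of $u^*$. In this sense the dynamics selects the speed $\omega$.

Both theorems require $\lambda$ near $1$. We do not prove global uniqueness, or convergence of the far field to a periodic wave train.

### Method

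As in [13, 16], we encode the densities in one scalar function on the universal cover of the punctured plane. We glue a triple junction to three curved fronts. In place of the orthogonality condition of the usual reduction (compare [5]), we feed the error back into the curvature of the fronts. The resulting operator is coercive.

Proposition 6.1 then reduces the full system to the scalar equation, including at the triple point and for time-dependent solutions. It gives both existence for finite $\beta$, by a degree argument in the spirit of [3], and nonlinear stability.

## 2. Fronts and the junction

Fix $\rho$ and let $\varepsilon$ be small. Until Section 9, constants are independent of $\varepsilon$. Put
$$\sigma=2\pi/3,\qquad L=\log^2(1/\varepsilon),\qquad\delta_0=\varepsilon^{9/10},\qquad\hat r=\min(r,1).$$
We write $X\lesssim Y$ for $X\le CL^CY$. Terms of size $e^{-cL}$ are smaller than every power of $\varepsilon$, and we call them negligible. Fix a smooth cutoff $\zeta$, equal to $1$ on $[-1,1]$ and supported in $(-2,2)$.

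On functions of $(r,\theta-\omega t)$, the operator $H$ acts as $\mathcal H=-\Delta-\omega\partial_\theta$. We always obtain local estimates for $\mathcal H$ from the standard ones for $H$ [9]. They are therefore uniform even where $\omega r$ is large.

### The front

For small $|c|$, let $Q_c$ be the increasing solution of
$$Q''+cQ'+f(Q)=0,\qquad Q(0)=0,\quad Q(\infty)=1.$$
It lies on the stable manifold of a saddle, so it depends smoothly on $c$ and has exponential tails. Integration gives
$$Q_0'=(1-Q_0)\sqrt{(1+2Q_0)/3}\ \ge f(Q_0),\qquad Q_c'(0)^2=\tfrac13+2c\int_0^\infty Q_c'^2 .$$
Define $\varepsilon$ by
$$\lambda=Q_\varepsilon'(0)/Q_{-\varepsilon}'(0)=1+\tfrac{18-4\sqrt3}{5}\,\varepsilon+O(\varepsilon^2).$$
Put $q(n)=Q_\varepsilon(n)$ for $n\ge0$ and $q(n)=-\lambda Q_{-\varepsilon}(-n)$ for $n<0$. Then $q\in C^3$ and
$$q''+\varepsilon q'+q(1-q^+-\lambda q^-)=0.$$
Moreover $q=q_0+O(\varepsilon)$ in $C^2$, where $q_0$ is the odd extension of $Q_0$.

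### Twisted functions

On the cover $\{r>0,\ \theta\in\mathbb R\}$, put $z=re^{i\theta}$ and $\mathcal T\phi=-\lambda\phi(r,\theta+\sigma)$. Call $\phi$ *twisted* if $\mathcal T^3\phi=\phi$, and *equivariant* if $\mathcal T\phi=\phi$. Let
$$\alpha=\frac{\log\lambda}\sigma,\qquad\iota=\frac{2\alpha^2}3,\qquad p=\frac32+\iota,\qquad m=e^{\alpha\theta}r^\iota\quad(r\le1).$$
If $\phi$ is twisted, then $m\phi$ is *antiperiodic*: it changes sign after one turn. All integrals are taken over one turn. Antiperiodic functions have half-integer Fourier modes, so they satisfy Hardy's inequality
$$\int\psi^2/r^2\le4\int|\nabla\psi|^2.\tag{2.1}$$

Let $Y(r,t)=\|m\phi\|_{L^2(d\theta)}$. Multiplying $H\phi$ by $m^2\phi$ and integrating in $\theta$ gives, for $r\le1$,
$$Y_t-Y_{rr}-\frac{1-2\iota}rY_r+\frac{k^2-\alpha^2-\iota^2}{r^2}Y\le\|mH\phi\|_{L^2(d\theta)}.\tag{2.2}$$
Here $k$ is the lowest frequency in $m\phi$. Thus $k=\frac12$ in general, and $k=\frac32$ for equivariant $\phi$. For fixed $|\nu|<k$ and small $\alpha$, the left side maps $r^\nu$ to at least $cr^{\nu-2}$.

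**Lemma 2.1.** Let $\phi$ be equivariant with $m\phi\in H^1(B_1)$, and let $|\omega|\le1$. Suppose that $\|m\phi\|_{L^2(B_1)}\le M$ and $m|\mathcal H\phi|\le M+2m|\phi|$. Then $\phi=\operatorname{Im}(c_*z^{3/2+i\alpha})+\phi_1$, where $|c_*|\le CM$ and
$$m(|\phi_1|+r|\nabla\phi_1|)\le CMr^2\qquad(r\le\tfrac12).$$

*Proof.* By (2.1), $\liminf_{r\to0}Y=0$. Comparison in (2.2) gives $Y\le CMr$. Interior estimates then give $m|\Delta\phi|\le CM$.

The coefficient $v$ of $e^{3i\theta/2}$ in $e^{\alpha\theta}\phi$ solves
$$v''+v'/r-(\tfrac32+i\alpha)^2v/r^2=O(Mr^{-\iota}).$$
So $v$ is a multiple of $r^{3/2+i\alpha}$, up to $O(Mr^{2-\iota})$. After removing this mode and its conjugate, we have $k=\frac92$. The barrier $CMr^2$ and interior estimates finish the proof. ∎

### The symmetric junction

**Lemma 2.2.** There is a solution of $-\Delta J=J(1-|J|)$ on the cover that is odd in $\theta$, is positive in $\Sigma=\{0<\theta<\sigma\}$, and satisfies $J(r,\theta+\sigma)=-J(r,\theta)$. It has the following properties.

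(a) In $\Sigma$, $J=Q_0(\operatorname{dist}(x,\partial\Sigma))+O(e^{-cr})$. Near the origin, $J=c_J\operatorname{Im}z^{3/2}+O(r^2)$ with $c_J>0$.

(b) If $\psi\in H^1$ is antiperiodic and supported in $B_\ell$ with $\ell\ge1$, then
$$\mathcal Q_J(\psi):=\int|\nabla\psi|^2+(2|J|-1)\psi^2\ge c\ell^{-2}\int\psi^2.$$

*Proof.* Let $d_1,d_2$ be the distances to the two lines bounding $\Sigma$, and put $p_k=Q_0(d_k)$. Then $\min(p_1,p_2)$ is a supersolution. Since $\nabla d_1\cdot\nabla d_2=\frac12$,
$$-\Delta(p_1p_2)-f(p_1p_2)=f(p_1)f(p_2)-Q_0'(d_1)Q_0'(d_2)\le0.$$
The Dirichlet parabolic flow in $\Sigma$ starting from $\min(p_1,p_2)$ therefore decreases to a solution $J\ge p_1p_2$. Extend $J$ by odd reflection. Part (a) follows from these bounds and from Lemma 2.1 with $\alpha=0$. We have $c_J>0$ because $J$ is positive and superharmonic in $\Sigma$.

By comparison with translates and reflections, the flow preserves two properties of its initial datum. The solution increases in every direction belonging to $\overline\Sigma$, and it decreases with the distance from the bisector. Applying this in each sector, together with the strong maximum principle, gives
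$$J_x>0\ \text{ for }0<\theta<2\pi,\qquad J_y>0\ \text{ for }|\theta|<\pi.$$
Both functions solve the linearized equation.

Split $\psi=\psi_o+\psi_e$ into its odd and even parts in $\theta$. Then $\psi_o$ vanishes at $\theta=0,2\pi$, and $\psi_e$ vanishes at $\theta=\pm\pi$. Picone's identity gives
$$\mathcal Q_J(\psi)=\mathcal Q_J(\psi_o)+\mathcal Q_J(\psi_e)\ge\int J_x^2|\nabla(\psi_o/J_x)|^2+\int J_y^2|\nabla(\psi_e/J_y)|^2 .$$

Let $G$ be the part of $\{r\ge\frac14,\ \frac\pi6\le\theta\le\frac{5\pi}6\}$ within a large fixed distance of the ray $\theta=\sigma$. By (a), $J_x$ and $J_y$ lie between positive constants on $G$. Poincaré's inequality on this half-strip yields $\int_G\psi^2\le C\ell^2\mathcal Q_J(\psi)$. The same holds for the rotations of $G$ by $\pm\sigma$, and the three sets cover $\{|J|<\frac34\}\setminus B_{1/4}$. Finally,
$$\mathcal Q_J(\psi)\ge\int|\nabla\psi|^2+\tfrac12\int\psi^2-\tfrac32\int_{|J|<3/4}\psi^2,$$
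and (2.1) absorbs the contribution of $B_{1/4}$. ∎

## 3. The rotating curve

Let $X(s)\in\mathbb C$ be parametrized by arclength, with $X(0)=0$ and $X'(0)=1$. Put $N=iX'$, and define $\kappa$ by $N'=\kappa X'$. With $A=X\cdot X'$ and $P=X\cdot N$,
$$A'=1-\kappa P,\qquad P'=\kappa A,\qquad A^2+P^2=r^2.$$
While $A>0$, the curve is a graph $\theta=\gamma(r)$, with $d\gamma/dr=-P/(rA)$ and $dP/dr=r\kappa$.

Rotation with speed $\Omega$ has normal velocity $\Omega A$. So the law of motion reads $\kappa=1-\Omega A$, that is,
$$\frac{dP}{dr}=r\big(1-\Omega\sqrt{r^2-P^2}\big),\qquad P(0)=0.\tag{3.1}$$
Equations of this kind are classical [1, 7, 8]. We prove what we need.

**Lemma 3.1.** There are a number $\Omega(\infty)>0$ and a decreasing homeomorphism $\Omega:(0,\infty)\to(\Omega(\infty),\infty)$ with the following properties. The solution with speed $\Omega(\rho)$ has $A,P>0$ for $0<r<\rho$. If $\rho<\infty$, then $P=0$ at $r=\rho$. If $\rho=\infty$, then $\Omega A\to1$.

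*Proof.* We have $\kappa'=-\Omega A'$ and $A''=\Omega PA'-\kappa^2A$. Initially $A'=\kappa=1$, and the two cannot vanish together. There are three cases.

- (i) $A'$ vanishes first. Then $A$ is concave and decreasing until it vanishes, so $P$ stays positive and reaches $r$.
- (ii) $\kappa$ vanishes first. Then $\kappa$ stays negative, and $\kappa'\le-\Omega$ while $P\ge0$. So $P$ crosses zero transversally.
- (iii) Neither vanishes. Then $A<1/\Omega$, $r\to\infty$ and $0<\kappa<1/P$. Hence $\Omega A\to1$ and $r-P\to0$.

Cases (i) and (ii) are open in $\Omega$. Case (i) holds for $\Omega=0$. For $\Omega\ge3$, (3.1) gives $P\le r^2/2-\Omega r^3/6$ while $P\ge0$ and $r\le1$. So (ii) holds, with a zero at some $r\le3/\Omega$.

By comparison, $P$ is strictly decreasing in $\Omega$. The difference of two positive solutions increases in $r$, so (iii) holds for exactly one value $\Omega(\infty)$. In case (ii), the zero is continuous and decreasing in $\Omega$. By continuous dependence, it tends to infinity as $\Omega\downarrow\Omega(\infty)$. ∎

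Put $r_\partial=\min(r,R-r)$. Call a continuous function $h(r)$ *admissible* if it vanishes for $r\le3L^2$ and
$$|h|\le\bar h:=\varepsilon^{3/2}+\delta_0\exp(-\varepsilon^{1/10}r_\partial).$$

**Lemma 3.2.** For each admissible $h$ there are a number $\omega$ and a curve $\Gamma=\{\theta=\gamma(r)\}$, depending continuously on $h$ under locally uniform convergence, such that
$$\kappa=\varepsilon+h-\omega A.\tag{3.2}$$
Uniformly in $h$, we have $\omega/\varepsilon^2\to\Omega(\rho)$ and $\varepsilon\Gamma\to\Gamma_\rho$ in $C^1_{\rm loc}$. Moreover $|\kappa|+|\gamma'|\le C\delta_0$ and $A\asymp\min(r,1/\varepsilon)$.

If $\rho<\infty$, then $\Gamma$ meets $\partial B_R$ orthogonally, and both convergences have rate $O(\varepsilon^{1/2})$. If $\rho=\infty$, then for $\varepsilon r\ge C$ we have $P>0$ and
$$|\omega A/\varepsilon-1|\le2\varepsilon^{1/2}+3/(\varepsilon r).$$

*Proof.* After rescaling, $\kappa=1+\tilde h-\Omega A$, where $\int_0^r|\tilde h|\le C(1+r)\varepsilon^{1/2}$. The ratio $P/r$ solves a Volterra equation. While $|P|<r$, it depends in a locally Lipschitz way on $(\Omega,\tilde h)\in\mathbb R\times L^1$, and $\partial_\Omega P<0$. For $\rho<\infty$, we solve $P(\rho)=0$ by the implicit function theorem.

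Let $\rho=\infty$. Then $|\tilde h|\le2\varepsilon^{1/2}$ for $r\ge1$. For large $r_1$, consider the strip
$$r\ge r_1,\qquad P>0,\qquad|\Omega A-1|\le\tfrac12.$$
In it, $\Omega A-1>2\varepsilon^{1/2}$ implies $A'>1$, while $1-\Omega A>2\varepsilon^{1/2}+3/r$ implies $A'<-\frac12$. Either inequality persists and forces a transversal exit.

Fix a small $\eta>0$. For small $\varepsilon$, all solutions with $|\Omega-\Omega(\infty)|\le\eta$ lie in the strip at $r_1$. By Lemma 3.1, the two extreme ones leave through opposite sides. So some solution never leaves, and it satisfies the stated bound. It is unique, as in Lemma 3.1, and hence continuous in $h$.

The remaining bounds follow from (3.2) and $|P|\le\min(r,C\delta_0r^2)$. ∎

For $\rho<\infty$, let $s_*$ be the length of $\Gamma_\rho$, and define
$$\mathcal Jv=-v''+\Omega Pv'-\kappa^2v=-\varpi^{-1}(\varpi v')'-\kappa^2v,\qquad\varpi=e^{-\Omega\int_0^sP}.$$
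Put $b_0=A$ and $b_1=N$. Since $N'=-i\kappa N$, direct computation gives
$$\mathcal Jb_0=0,\qquad(\mathcal J+i\Omega)b_1=0.$$
At $s_*$ we always impose $(v/b_0)'=0$, that is, $v'=v/\rho$. Let $\mathcal J_0$ be the operator with $v(0)=0$. Let $\mathcal J_1$ be the operator with $(v/b_1)'(0)=0$, that is, $v'(0)=-iv(0)$.

The operator $\mathcal J_0$ is self-adjoint in $L^2(\varpi\,ds)$. Since $b_0>0$, its eigenvalues are $0=\lambda_0<\lambda_1<\cdots$. The operator $\mathcal J_1$ governs displacements of the junction. Define
$$\mathcal R=\{\rho:\ \mathcal J_1+\Lambda\text{ is invertible whenever }\operatorname{Re}\Lambda\ge0\}.$$

**Lemma 3.3.** The set $\mathcal R$ is open and unbounded.

*Proof.* The operator $\mathcal J_1$ is sectorial, has compact resolvent, and depends continuously on $\rho$. So $\mathcal R$ is open.

Let $v_\Lambda\not\equiv0$ solve $(\mathcal J+\Lambda)v=0$ with the condition at $s_*$. Then
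$$\varpi\operatorname{Im}(v_\Lambda'\bar v_\Lambda)(s)=-\operatorname{Im}\Lambda\int_s^{s_*}\varpi|v_\Lambda|^2.\tag{3.3}$$
Hence $\mathcal J_1+\Lambda$ can fail to be invertible only if $\operatorname{Im}\Lambda>0$. For such $\Lambda$, the function $v_\Lambda$ has no zero. Normalize $v_\Lambda(0)=1$, and put $\Xi(\rho)=v_{i\Omega}'(0)+i$.

We claim that $\rho\in\mathcal R$ if $\Xi\in i(0,\infty)$. Otherwise $v_\Lambda'(0)=-i$ for some $\Lambda$ with $\operatorname{Re}\Lambda\ge0$ and $\operatorname{Im}\Lambda>0$. Let $e_n$ be the real orthonormal eigenfunctions of $\mathcal J_0$. Green's formula gives $\int\varpi v_\Lambda e_n=e_n'(0)/(\Lambda+\lambda_n)$, and also
$$\Xi=(\Lambda-i\Omega)\int\varpi v_\Lambda v_{i\Omega}=(\Lambda-i\Omega)\sum_n\frac{e_n'(0)^2}{(\Lambda+\lambda_n)(i\Omega+\lambda_n)}.$$
Each factor in the denominators has argument in $(0,\frac\pi2]$, and in $(0,\frac\pi2)$ if $n\ge1$. So the sum has negative imaginary part. Dividing $\Xi$ by the sum gives $\operatorname{Re}\Lambda<0$, a contradiction.

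Next, the weighted Wronskian of $v_{i\Omega}$ and $b_1$ is constant, so
$$\Xi=\varpi(s_*)\,v_{i\Omega}(s_*)\,e^{-i\int_0^{s_*}\kappa}\,\big(\rho^{-1}+i\kappa(s_*)\big)\ne0.$$
By (3.3), the argument of $v_{i\Omega}$ decreases in $s$. So $\Xi(\rho)$ has a continuous argument that is at most $\frac\pi2-\int\kappa$. Since $\Gamma_\rho$ is radial at both ends, Fatou's lemma gives
$$\int_0^{s_*}\kappa\,ds=\int_0^\rho\frac P{rA}\,dr\to\infty\qquad(\rho\to\infty).$$
Therefore $\Xi\in i(0,\infty)$ along a sequence $\rho\to\infty$. ∎

## 4. The approximate solution and a linear estimate

We work in a bounded disc $B$, in one of two cases.

- **(N)** Here $\rho<\infty$ and $B=B_R$, with Neumann conditions.
- **(D)** Here $\rho=\infty$ and $B=B_{R'}$, with $R'\ge1/\varepsilon$ arbitrary. Perturbations vanish on $\partial B$ and are extended by zero. No estimate depends on $R'$.

Fix an admissible $h$. Let $\Gamma_j$, $j\in\mathbb Z$, be the rotation of $\Gamma$ by $j\sigma$ on the cover. Let $\tilde\gamma$ interpolate smoothly between $-\frac{2\alpha}3\log r$ for $r\le1$ and a unit-scale mollification of $\gamma$ for $r\ge2$. Put
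$$\vartheta=\theta-\tilde\gamma(r),\qquad m=e^{\alpha\vartheta}.$$
This extends the earlier weight $m$, and $|\nabla^k\vartheta|\le C\hat r^{-k}$ for $k=1,2$.

The *tube* around $\Gamma$ is $\{X(s)+nN(s):s\ge L^2/2,\ |n|\le2L\}$. The tubes around the $\Gamma_j$ are disjoint, because $\vartheta=j\sigma+o(1)$ in the $j$th one. Each tube is embedded. Indeed, two points of $\Gamma$ within distance $4L$ on the cover are joined by an arc of length $O(L)$, since locally either $ds/dr$ is bounded or $\gamma$ is monotone. Such an arc is almost straight.

In the tube,
$$\Delta n=\frac\kappa{1+\kappa n},\quad\partial_\theta n=A,\quad|\nabla s|=\frac1{1+\kappa n},\quad\partial_\theta s=-\frac{P+n}{1+\kappa n}.\tag{4.1}$$
In case (N), let $s_*$ now denote the length of $\Gamma$. Points of the tube on $\partial B$ satisfy $0\le s_*-s\lesssim\varepsilon$.

### The approximate solution

Put
$$W^{\rm in}=e^{-\alpha\theta}J+c_J\zeta(r)\big(\operatorname{Im}z^{3/2+i\alpha}-e^{-\alpha\theta}\operatorname{Im}z^{3/2}\big).$$
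Let $W^{\rm out}$ equal $(-\lambda)^{-j}q(n)$ for $|n|\le L$ in the $j$th tube. Let it equal $(-\lambda)^{-j}$ between tubes $j$ and $j+1$, and interpolate with $\zeta(n/L)$. Set
$$W=\zeta(r/L^2)W^{\rm in}+(1-\zeta(r/L^2))W^{\rm out}.$$
In case (N), add to $W$ the term
$$\frac R2\,\zeta(R-r)\int_{\theta-(R-r)/R}^{\theta+(R-r)/R}\partial_rW^{\rm out}(R,\theta')\,d\theta' .$$
This makes $\partial_rW=0$ on $\partial B$. The added term is $\lesssim\varepsilon$ in $C^2$, because $\partial_rn=(P+n)/R$ on $\partial B$.

The function $W$ is equivariant. Lemmas 2.1 and 2.2 and Hopf's lemma give
$$m(|W|+\hat r|\nabla W|)\ge c\hat r^p,\qquad m\hat r^k|\nabla^kW|\le C\hat r^p\quad(k\le2).\tag{4.2}$$
The zero set of $W$ consists of one curve near each $\{\vartheta=j\sigma\}$. Also $(-1)^jmW\ge c\hat r^p$ wherever $\vartheta/\sigma-j\in[\frac1{10},\frac9{10}]$.

Let $w$ be any equivariant function with the same sign as $W$ on these last sets. Wherever $|\vartheta/\sigma-j|\le\frac9{10}$, define
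$$u_j=((-\lambda)^jw)^+,\qquad u_{j-1}=((-\lambda)^{j-1}w)^+,\qquad u_{j+1}=0.$$
These formulas are consistent. They define three segregated densities in the plane, which are rotations of one another. Put $\mathsf f(w)=w(1-\sum u_j)$. Locally this is a $C^{1,1}$ function of $w$, with derivative $1-2\sum u_j$. We write $\bar u_j$ for the densities of $W$, and $\bar u=\sum\bar u_j$.

In each tube define
$$\langle\phi\rangle(s)=\int_{-L}^L\phi(s,n)q'(n)\,dn,\qquad\mathcal Bk=k(s)q'(n)\mathbf 1_{|n|\le L},\qquad\mathcal K\phi=\mathcal B(\chi\langle\phi\rangle).$$
The smooth cutoff $\chi(s)$ rises from $0$ to $1$ on $3L^2\le r(s)\le4L^2$. In case (N), it returns to $0$ on $R-2\le r(s)\le R-1$. Functions given in one tube are extended to the others by the relevant symmetry.

By (3.2) and (4.1),
$$\mathcal Hq(n)-\mathsf f(q(n))=\Big(-h+\frac{\kappa^2n}{1+\kappa n}\Big)q'(n).$$
It follows that
$$\mathcal HW-\mathsf f(W)=-\mathcal Bh+E_1+E_2,\qquad m|E_1|\lesssim\delta_0^2,\quad m|E_2|\lesssim\varepsilon.\tag{4.3}$$
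Here $E_1$ is supported in the tubes, and $E_2$ within distance $3L^2$ of the endpoints of the $\Gamma_j$. Near the origin, we used that $\operatorname{Im}z^{3/2+i\alpha}$ is harmonic and that the remainder of $J$ obeys Lemma 2.1. In the gluing annulus, we used that $W^{\rm in}-W^{\rm out}\lesssim\varepsilon$ in $C^2$.

### Coercivity

For antiperiodic $\psi$, let
$$\mathcal Q(\psi)=\int|\nabla\psi|^2+(2\bar u-1)\psi^2,\qquad\mathcal E(\psi)=\mathcal Q(\psi)+\sum_{j=0}^2\int_{\Gamma_j}\chi\langle\psi\rangle^2ds .$$

**Lemma 4.1.** We have $\mathcal Q(\psi)\ge-\varepsilon^{1/6}\|\psi\|_2^2$ and $\mathcal E(\psi)\ge cL^{-4}\|\psi\|_{H^1}^2$.

*Proof.* Since $\mathcal Q\ge\|\nabla\psi\|_2^2-\|\psi\|_2^2$, it suffices to prove $L^2$ lower bounds. Let $5L^2\le\ell\le\varepsilon^{-1/10}$.

*The core.* In $B_{2\ell}$ we have $|\bar u-|J||\lesssim\delta_0\ell^2\ll\ell^{-2}$. For $\psi$ supported there, Lemma 2.2 gives $\mathcal Q(\psi)\ge c\ell^{-2}\|\psi\|_2^2$.

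*The arms.* We argue as in [2]. Consider $-\partial_n^2+2|q_0|-1$ on $(-L,L)$ with Neumann conditions. Its second eigenfunction is odd. On odd functions, Picone's identity with $Q_0$ bounds the quadratic form below by $\int|q_0|\psi^2$. So the second eigenvalue is at least $c$. Also $q_0'$ is a null function up to negligible errors.

Let $\Pi$ be the projection onto $q'$ on each normal segment $|n|\le L$, with $\Pi=0$ elsewhere. Outside these segments the potential exceeds $\frac12$. Integrating in $s$, we find for $\psi$ supported in $\{r\ge\ell\}$ that
$$\mathcal Q(\psi)\ge c\|\partial_s\psi\|_{L^2(|n|\le L)}^2+c\|\psi-\Pi\psi\|_2^2-\varepsilon^{1/3}\|\psi\|_{H^1}^2.$$
In case (N), we omit the segments with $s>s_*-\varepsilon^{1/2}$. By the trace inequality, this costs $O(\varepsilon^{1/2})\|\psi\|_{H^1}^2$.

The extra term in $\mathcal E$ controls $\Pi\psi$ where $\chi=1$. Poincaré's inequality in $s$ controls it on the remaining bounded interval. Hence $\mathcal E(\psi)\ge c\|\psi\|_2^2$ for such $\psi$.

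*Patching.* Let $\Theta=\frac\pi2\min\{1,(r/\ell-1)_+^2\}$. Then
$$\mathcal Q(\psi)=\mathcal Q(\psi\cos\Theta)+\mathcal Q(\psi\sin\Theta)-\int|\nabla\Theta|^2\psi^2.$$
Taking $\ell=\varepsilon^{-1/10}$ proves the first claim.

Now take $\ell=5L^2$. For any $\eta>0$,
$$|\nabla\Theta|^2\le\pi^2\ell^{-2}\sin\Theta\le\eta\sin^2\Theta+C_\eta\ell^{-4}.$$
Where $\Theta$ varies, $r$ changes along a normal segment by $O(n^2/\ell+\delta_0\ell|n|)$. So $\langle\psi\sin\Theta\rangle=\sin\Theta\,\langle\psi\rangle$, up to $O(\ell^{-2})\|\psi\|_2$ in $L^2(ds)$. Therefore
$$2\mathcal E(\psi)\ge c\ell^{-2}\|\psi\cos\Theta\|_2^2+c\|\psi\sin\Theta\|_2^2-C\ell^{-4}\|\psi\|_2^2,$$
which proves the second claim. ∎

Let $V$ be the space of twisted $\phi$ with $m\phi\in H^1(B)$, vanishing on $\partial B$ in case (D). Let $V'$ be its dual for the pairing $\int m^2\phi\bar\psi$. Put $\mathcal A=\mathcal H-1+2\bar u+\mathcal K$ and $\mu=L^{-6}$.

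**Lemma 4.2.** (a) For $\operatorname{Re}\Lambda\ge0$, the operator $\mathcal A+\Lambda:V\to V'$ has an inverse of norm $\lesssim1$.

(b) Let $\Lambda\ge0$ and $(\mathcal A+\Lambda)\phi=g_1+g_2$, and fix $r_0>0$. Suppose that $m|g_1|\le M_1$. Suppose that $g_2$ is supported in $\{r_\partial\le3L^2\}$, that $\|\hat rmg_2\|_2\le M_2$, and that $m|g_2|\le M_2$ for $r\ge r_0/2$. Then
$$\|m\phi\|_{L^2(B_1(x))}\lesssim M_1+M_2e^{-\mu r_\partial(x)}.$$
For $|x|\ge r_0$, the same bound holds for $m|\phi(x)|$, and also for $m|\nabla\phi(x)|$ if $\Lambda=0$.

*Proof.* Let $\mathsf w=e^{-\mu|x-x_0|}$ and $\psi=\mathsf wm\phi$. On a given circle centred at the origin, choose $x_0$ to maximize $\|\psi\|_2$. Then $\int\partial_\theta(\mathsf w^2)m^2\phi^2=0$. Testing the equation with $\mathsf w^2m^2\phi$ gives
$$\mathcal Q(\psi)-\int|\nabla\log(\mathsf wm)|^2\psi^2+(\Lambda+\alpha\omega)\|\psi\|_2^2+\int\mathsf w^2m^2\phi\,\mathcal K\phi=\int\mathsf wm(g_1+g_2)\psi .$$

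By (2.1), the second term is $O(\mu^2)\|\psi\|_{H^1}^2$. Along a normal segment, $\mathsf wm$ and the Jacobian vary by a factor $1+O(\mu L)$. So the left side is at least $\mathcal E(\psi)-C\mu L\|\psi\|_{H^1}^2$. Lemma 4.1 and (2.1) now give
$$\|\psi\|_{H^1}\lesssim\|\hat r\mathsf wm(g_1+g_2)\|_2.$$
This proves the $L^2$ bound at every point of the circle. The same computation with $\mathsf w=1$, taking real parts, proves (a) by the Lax–Milgram theorem.

In the non-rotating frame, $\mathcal K\phi$ is now locally bounded in $L^\infty_tL^2_x$. In two dimensions this suffices for the local maximum estimate for $|\phi|$, and the term with $\Lambda$ has a favourable sign. Then $\mathcal K\phi$ is bounded, and the gradient estimate follows. ∎

## 5. Proof of Theorem A for $\beta=\infty$

Consider the closed convex set of pairs $(h,v)$ with the following properties. The function $h$ is admissible, and in case (D) it vanishes for $r\ge R'+2L$. The function $v$ is continuous, satisfies $v(r,\theta+\sigma)=-v(r,\theta)$, and obeys $|v|\le\delta_0\hat r^p$.

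Given such a pair, put $\phi=v/m$ and
$$\mathcal N=\mathsf f(W+\phi)-\mathsf f(W)-(1-2\bar u)\phi.$$
Then $m|\mathcal N|\le Cv^2$. Solve $\mathcal A\tilde\phi=\mathcal N-E_1-E_2$, and set $\tilde h=-\chi\langle\tilde\phi\rangle$. Lemmas 4.2 and 2.1 give
$$m(|\tilde\phi|+\hat r|\nabla\tilde\phi|)\lesssim\varepsilon\hat r^p,\qquad|\tilde h|\lesssim\delta_0^2+\varepsilon e^{-\mu r_\partial}.\tag{5.1}$$
So $(h,v)\mapsto(\tilde h,m\tilde\phi)$ maps our set into itself. In the uniform norm it is compact by (5.1), and continuous by uniqueness for the linear problem.

Schauder's theorem gives a fixed point $(h,m\phi^*)$. There $\mathcal K\phi^*=-\mathcal Bh$. By (4.3), $w^*=W+\phi^*$ solves
$$\mathcal Hw^*=\mathsf f(w^*).$$
In case (D), we let $R'\to\infty$ along a subsequence. The bounds (5.1) persist.

By (4.2) and (5.1), the zero set of $w^*$ consists of one regular curve near each $\{\vartheta=j\sigma\}$. Lemma 2.1 gives its form at the origin.

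The densities $u_j^*$ of $w^*$ are Lipschitz and solve the logistic equation where they are positive. On their common interface, $|\nabla u_j^*|=\lambda|\nabla u_{j-1}^*|$. This gives (1.2) away from the origin, and a point is removable for Lipschitz functions. Statements 1 and 2 follow from (5.1) and Lemmas 2.2 and 3.2. ∎

In case (N), $\|m(E_1+E_2)\|_2\lesssim\varepsilon$, because the tubes have area $\lesssim1/\varepsilon$. Lemma 4.2(a) and elliptic regularity therefore give
$$\|m\phi^*\|_{H^2(r>1)}+\|h\|_{H^1}\lesssim\varepsilon.\tag{5.2}$$

## 6. From the system to the scalar equation

We now use the non-rotating frame. Let $\bar w$ be a reference function rotating with speed $\omega$; the functions $\vartheta$ and $m$ rotate with it. Let $\bar u_i$ be its densities, $\bar u$ their sum, and $F=H\bar w-\mathsf f(\bar w)$.

Let $u\ge0$ be a classical solution of
$$Hu_i+\Lambda(u_i-\bar u_i)=f(u_i)-\beta u_i\sum_{j\ne i}a_{ij}u_j\qquad\text{in }B\times(t_0,t_1],\tag{6.1}$$
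with Neumann conditions in case (N), and with $u_i=\bar u_i$ on $\partial B$ in case (D). We consider two settings.

- **(I)** $\bar w=W$, $\ \delta=\delta_0$, $\ \Lambda\ge0$ and $a=a^\lambda$.
- **(II)** $\bar w=w^*$, $\ 0<\delta\le\delta_0$, $\ \Lambda=0$ and $|a-a^\lambda|\le\delta^2$.

In both settings $m|F|\le C\delta$. Put $e_i=u_i-\bar u_i$ and $D=\sum|e_i|$. Define a twisted function by
$$\Phi=(-\lambda)^{-j}(e_j-\lambda e_{j-1})\qquad\text{where }|\vartheta-j\sigma|<\sigma/2.$$

**Proposition 6.1.** There are $r_0\in(0,\frac14)$ and $C$ with the following property. Suppose that $D\le\delta$ and $\beta\ge\beta_0(\varepsilon,\delta)$. Then, for $t\ge t_0+5$, there is a twisted $\phi$ that vanishes near the origin, satisfies the homogeneous boundary condition, and has these properties.

(a) It solves $(H+\Lambda-1+2\bar u)\phi=-F+g_1+g_2$. Here $m|g_1|\le C\delta^2$, while $g_2$ is supported in $\{r\le r_0/2\}$ and $\|rmg_2\|_2\le C\delta^{9/8}$.

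(b) For $r\ge r_0$, we have $m|\phi-\Phi|\le C\delta^2$ and $D\le Cm|\phi|+C\delta^2$. Also $\|m(\phi-\Phi)\|_{L^2(B_1)}\le C\delta^{9/8}$.

(c) For $r\le r_0$, we have $D\le\delta/4$.

If $D(t_0)\le\delta^2$, all this holds for $t\ge t_0$, with $\phi(t_0)=0$. If $u$ is an equivariant wave rotating with speed $\omega$, then so is $\phi$. The threshold $\beta_0$ is independent of $\Lambda$, $h$ and $R'$, and is locally bounded in $\delta>0$.

*Proof.* Each of Steps 1–5 uses at most one unit of time. No time is lost if $D(t_0)\le\delta^2$.

**Step 1: $\min(u_i,u_j)\le2\delta^2$ for $i\ne j$.** The $\bar u_i$ are uniformly Lipschitz in $(x,t)$, and $(H+\Lambda)u_i\le1+\Lambda\bar u_i$. If $\Lambda\ge\Lambda_0(\delta)$, quadratic barriers on small cylinders give $u_i\le\bar u_i+2\delta^2$. This implies the claim.

Now let $\Lambda\le\Lambda_0$, so that $Hu_i\le C(\delta)$. Barriers give the same bound near a Dirichlet boundary, and near $t=t_0$ if $D(t_0)\le\delta^2$.

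At any other point, suppose that $u_i,u_j>2\delta^2$. Near a Neumann boundary we first reflect. Let $M_l(k)$ be the supremum of $u_l$ on the backward cylinder of radius $2^{-k}$ at that point. Given $k_0$, some $k\in[k_0,2k_0]$ satisfies
$$M_l(k)-M_l(k+1)\le4/k_0\qquad\text{for both }l=i,j.$$
Apply the weak Harnack inequality to $M_l(k)-u_l$. If $k_0=k_0(\delta)$ is large, each of $u_i,u_j$ exceeds $\delta^2$ on two thirds of the same subcylinder. On that subcylinder, $\iint u_iu_j\ge c(\delta)$. But testing (6.1) with a cutoff gives $\beta\iint u_iu_j\le C(\delta)$. This is impossible for large $\beta$.

**Step 2: the third species is quadratically small.** Put
$$\varrho=\delta^{1/p},\qquad Z=\delta^2\hat r^{-p}.$$
Cover $\{r\ge\varrho\}$, with bounded overlap, by parabolic cylinders $\mathcal C$ of radius $c\hat r$, intersected with the domain. On each $4\mathcal C$ we have $|\vartheta/\sigma-j|\le\frac9{10}$ for some $j$. Say $j=0$, so that $\bar u_1=0$ and $u_1\le\delta$ there.

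By Step 1, $u_1\le2\delta^2$ wherever $\bar u>2\delta$. By (4.2) and (5.1), the set $\{\bar u\le2\delta\}$ has relative measure at most $C\delta\hat r^{-p}$. Since $Hu_1\le u_1$, the mean value inequality gives $u_1\le CZ$ on $2\mathcal C$.

It follows that $\Phi=e_0-\lambda e_{-1}+O(Z)$ on $2\mathcal C$. By Step 1,
$$D\le Cm|\Phi|+CZ.\tag{6.2}$$

**Step 3: a scalar equation.** Step 1 gives $\bar u_0u_{-1}+\bar u_{-1}u_0\le C\delta^2$. Hence
$$f(u_0)-\lambda f(u_{-1})-H\bar w=G+O(Z),\qquad G:=(1-2\bar u)\Phi-F.$$
The cancellation behind (1.2) now yields
$$(H+\Lambda)(\hat u_0-\bar w)\ge G-CZ,\qquad(H+\Lambda)(-\lambda\hat u_{-1}-\bar w)\le G+CZ.$$
Both functions in parentheses equal $\Phi+O(Z)$.

Solve $(H+\Lambda)\phi_{\mathcal C}=G$ in $2\mathcal C$. Use the homogeneous condition on $\partial B$, and the data $e_0-\lambda e_{-1}$ on the rest of the parabolic boundary. If $D(t_0)\le\delta^2$, use zero data at $t=t_0$. By comparison, $|\phi_{\mathcal C}-\Phi|\le CZ$.

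On overlaps, the differences of the $\phi_{\mathcal C}$ solve the homogeneous equation. So their gradients are $O(Z/\hat r)$, uniformly in $\Lambda\ge0$. Patch the $\phi_{\mathcal C}$ with a partition of unity whose normal derivatives vanish on $\partial B$. The result $\phi^\circ$ satisfies, for $r\ge\varrho$,
$$m|\phi^\circ-\Phi|\le CZ,\qquad m|(H+\Lambda-1+2\bar u)\phi^\circ+F|\le CZ\hat r^{-2}.\tag{6.3}$$
If $u$ is an equivariant rotating wave, take the covering periodic in time. Then average $\phi^\circ$ over time in the rotating frame, and over $\mathcal T$. This preserves (6.3).

**Step 4: decay towards the origin.** Apply (2.2) to $\phi^\circ$ with $k=\frac12$. The term with $\Lambda$ has a favourable sign. We have $Y\le C\delta$, and the right side is at most $C\delta(1+\varrho^pr^{-p-2})$.

For $0<t-t'\le1$, a large multiple of
$$\delta\Big[(\varrho/r)^{2/5}+\big(r^2/(t-t')\big)^{1/5}\Big]$$
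is a supersolution in $\{\varrho<r<\frac14\sqrt{t-t'}\}$, because $\frac14-\frac4{25}-\frac1{80}>0$. It dominates $Y$ on the parabolic boundary. If $D(t_0)\le\delta^2$, we extend $\phi^\circ$ by zero to $t<t_0$. Interior estimates and (6.2) give
$$D+m|\phi^\circ|+rm|\nabla\phi^\circ|\le C\delta\big[(\varrho/r)^{2/5}+r^{2/5}\big]\qquad(2\varrho\le r\le1).\tag{6.4}$$

Set $\phi=(1-\zeta(r/\sqrt\varrho))\phi^\circ$. In the norm $\|rm\cdot\|_2$, the commutator with the cutoff is $O(\delta\varrho^{1/5})$. The error from (6.3) is $O(\delta^{3/2})$, and the discarded part of $F$ is $O(\delta\varrho)$. Since $p<\frac85$, all three are $O(\delta^{9/8})$. This proves (a). Part (b) follows from (6.2) and (6.3).

**Step 5: the triple point.** Put $\delta'=\delta/100$. We choose radii $r_3<r_2<r_1$, all fixed multiples of $\varrho$.

- By (6.4), choose $r_0$ and $r_1$ so that $D\le\delta'$ for $r_1\le r\le r_0$.
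- Choose $r_2$ so that $\bar u\le\delta'$ in $B_{r_2}$.
- Choose $r_3$ so that $\log(r_1/r_2)\le\frac1{100}\log(r_1/r_3)$.

In $B_{r_1}$, all densities are $O(\delta)$. Below, $o(\delta)$ refers to $\varepsilon\to0$, uniformly in $\delta\le\delta_0$.

Let $\eta_i(\vartheta)\in[0,1]$ be smooth, equal to $1$ near the interface that does not border species $i$, and equal to $0$ near the other two. Define
$$\psi_i=\sum_ke_k-2e_i+C_1\varepsilon\sum_k(u_k+\bar u_k)-10\delta^2\eta_i,\qquad M=\max_i\psi_i.$$
For two segregated vectors, $\max_i(\sum_ke_k-2e_i)=D$. So Step 1 gives $M=D+o(\delta)$ in $B_{r_1}$.

Take $C_1$ large. Since $a_{ij}-a_{ji}=O(\varepsilon)$, the competition terms in $H\psi_i$ are nonpositive. So are the singular parts of $H\psi_i$ on the two interfaces bordering species $i$.

On the third interface, Step 1 gives some $j\ne i$ with $u_j\le2\delta^2$. There
$$\psi_j-\psi_i=2u_i-2u_j+10\delta^2>0,$$
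so $\psi_i$ does not realize the maximum nearby. Hence, weakly in $\{r_3<r<r_1\}$,
$$(H+\Lambda)(M-C\varepsilon\delta)\le C(\delta+\delta^2\varrho^{-2}).$$

The annulus has size $O(\varrho)$. So the source contributes $o(\delta)$, as do the data from one time unit earlier. Comparison gives
$$D\le\delta'+\delta\,\frac{\log(r_1/r)}{\log(r_1/r_3)}+o(\delta)\le3\delta'\qquad(r_2\le r\le r_1).$$
Finally, $u_i\le4\delta'$ on $\partial B_{r_2}$, and $(H+\Lambda)(u_i-\delta')\le C\delta$ inside. Thus $u_i\le5\delta'$ and $D\le16\delta'$ in $B_{r_2}$. This proves (c). ∎

## 7. Proof of Theorem A for finite $\beta$

The unknowns are $e\in C(\overline B)$ and a continuous $h$ with the support conditions of Section 5. Put $U=\bar u_0+e$, where $\bar u_0$ is built from $h$. Let $u_i$ be the rotation of $U$ by $i\sigma$. Consider the bounded open set
$$\mathcal U=\{(e,h):\ D<\delta_0,\ |h|<\bar h\}.$$

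For $(e,h)\in\overline{\mathcal U}$ and $\Lambda\ge0$, solve
$$(\mathcal H+1+\Lambda)\tilde U=U^++f(U^+)-\beta U^+(u_1^++\lambda u_{-1}^+)+\Lambda\bar u_0$$
with the boundary condition of (6.1). Let $\tilde\Phi$ be the function $\Phi$ formed from $\tilde U$, and define
$$T_\Lambda(e,h)=(\tilde U-\bar u_0,\,-\chi\langle\tilde\Phi\rangle).$$
This is a compact homotopy. The quadratic barriers of Step 1 show that $T_\Lambda\to0$ uniformly as $\Lambda\to\infty$.

Suppose that $(e,h)\in\overline{\mathcal U}$ is a fixed point. The maximum principle gives $U\ge0$, so the associated rotating wave solves (6.1) in setting (I). Let $\phi$ be given by Proposition 6.1. Then $h=-\chi\langle\phi\rangle+O(\delta_0^2)$. By (4.3),
$$(\mathcal A+\Lambda)\phi=-E_1-E_2+g_2+O(\delta_0^2/m).$$
Since $\delta_0^{9/8}<\varepsilon$, Lemma 4.2 gives
$$m|\phi|\lesssim\delta_0^2+\varepsilon e^{-\mu r_\partial}\qquad(r\ge r_0).$$
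Hence $|h|\le\bar h/2$. Parts (b) and (c) of the proposition give $D\le\delta_0/2$.

So no fixed point lies on $\partial\mathcal U$, and the Leray–Schauder degree of $I-T_0$ on $\mathcal U$ equals $1$. A fixed point of $T_0$ is a rotating wave of (1.1) within $\delta_0$ of $(\bar u_i)$.

In case (D), $\beta_0$ does not depend on $R'$. We let $R'\to\infty$ and use local elliptic compactness. Statements 1 and 2 follow as before. ∎

## 8. Spectral stability

Let $\rho\in\mathcal R$, and put $\mathcal L=\mathcal H-1+2\sum u_i^*$. On twisted functions with the norm $\|m\phi\|_2$, this operator is sectorial and has compact resolvent.

The functions $\Psi_0=\partial_\theta w^*$ and $\Psi_1=(\partial_x+i\partial_y)w^*$ lie in $V$, since $m|\nabla^kw^*|\le Cr^{p-k}$ near the origin for $k\le2$. Differentiating the equation gives
$$(\mathcal L+\Lambda_l)\Psi_l=0,\qquad\Lambda_0=0,\quad\Lambda_1=i\omega.$$
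These identities hold weakly across the origin, by (2.1). The function $\Psi_0$ also satisfies the Neumann condition.

**Proposition 8.1.** The spectrum of $-\mathcal L$ in $\{\operatorname{Re}\Lambda\ge0\}$ consists of the algebraically simple eigenvalue $0$.

*Proof.* The quadratic form of $\mathcal L$ differs from $\mathcal Q(m\phi)$ by $\lesssim\varepsilon\|\phi\|_V^2$. By Lemma 4.1, an eigenvalue with $\operatorname{Re}\Lambda\ge0$ satisfies $|\Lambda|\le C\varepsilon^{1/6}$. Fix any $\Lambda$ in this range, and put
$$\varsigma=\varepsilon+|\Lambda|^{1/2}\le C\varepsilon^{1/12}.$$

The operator $\mathcal L$ commutes with $\mathcal T$. By conjugation, it suffices to treat the classes $\mathcal T=e^{il\sigma}$ for $l=0,1$. Class $l$ contains $\Psi_l$. In each class we construct an approximate right inverse.

**Step 1: the problem on the curve.** Dilate $\Gamma_\rho$ so that it has the same length $s_*$ as $\Gamma$. Mark its data with a superscript $0$, and let $\mathcal J,b_0,b_1,\varpi$ refer to it. By Lemma 3.2, (3.2) and (5.2),
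$$\|\kappa-\kappa^0\|_2+\|\kappa'\|_2\lesssim\varepsilon,\qquad|\omega-\omega^0|\lesssim\varepsilon^{5/2},$$
$$|N-N^0|+s^{-1}\big(|A-A^0|+|P-P^0|\big)\lesssim\varepsilon^{1/2}.$$

Let $k\in L^2(0,s_*)$ vanish for $s\le3L^2$. In class $l$, solve
$$(\mathcal J_l+\Lambda)v+\xi b_0=k.$$
For $l=1$, take $\xi=0$; this is possible because $\rho\in\mathcal R$. For $l=0$, take $v\perp b_0$ in $L^2(\varpi\,ds)$. The resolvent estimate and scaling give
$$\|v''\|_2+\varsigma\|v'\|_2+\varsigma^2\|v\|_2+|\xi|\,\|b_0\|_2\le C\|k\|_2.$$

Write $v=b_0y_0+b_1y_1$. In class $0$, take $y_1=0$. In class $1$, take $y_1=\zeta(4s/s_*)v/b_1$. In both classes $y_0'(s_*)=0$. Each pair $(b,y)=(b_j,y_j)$ satisfies
$$\|by''\|_2+\varsigma\|by'\|_2+\varsigma^2\|by\|_2+\varsigma^{1/2}\|by'\|_\infty+\varsigma^{3/2}\|by\|_\infty\le C\|k\|_2.\tag{8.1}$$
In class $0$, this uses $v(0)=0$ and the one-dimensional Hardy inequality.

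On $[0,3L^2]$ only $y_l$ is nonzero, and
$$(\varpi b_l^2y_l')'=\varpi b_l\big((\Lambda-il\omega^0)v+\xi b_0\big).$$
The boundary condition makes $b_l^2y_l'$ vanish at $s=0$. Therefore
$$|y_l'|+|y_l''|\lesssim\varsigma^{1/2}\|k\|_2\qquad(L^2\le s\le3L^2).\tag{8.2}$$

**Step 2: lifting to the disc.** In the tube, put
$$Y_j=y_j(L^2)+\zeta(n/L)\big(1-\zeta(s/L^2)\big)\big(y_j(s)-y_j(L^2)\big).$$
Outside the tubes, put $Y_j=y_j(L^2)$. Extend $\Upsilon=Y_0\Psi_0+Y_1\Psi_1$ to the other tubes so that it lies in class $l$. We claim that
$$\|(\mathcal L+\Lambda)\Upsilon+\xi\Psi_0-\mathcal Bk\|_{V'}\lesssim\varsigma^{1/2}\|k\|_2.\tag{8.3}$$
We use the identity
$$(\mathcal L+\Lambda)(Y\Psi_j)=\big(\mathcal HY+(\Lambda-\Lambda_j)Y\big)\Psi_j-2\nabla Y\cdot\nabla\Psi_j$$
and estimate the error region by region.

*The core.* For $r\le\frac52L^2$, the bound follows from (8.1) and (8.2).

*Away from the curves.* Where $u_i^*>\frac34$, we have $(\mathcal H+u_i^*)(1-u_i^*)=0$. Exponential barriers show that $\Psi_j$ and $\nabla\Psi_j$ are negligible at distance at least $L$ from the curves.

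*The tubes.* Let $s\ge2L^2$ and $|n|\le L$. By (5.1), (5.2) and Step 1,
$$|\Psi_j-b_jq'|\lesssim\varepsilon^{1/2}|b_j|,$$
$$|b_j|^{-1}|\nabla s\cdot\nabla\Psi_j-b_j'q'|+|\Delta s|+|\omega\partial_\theta s+\omega^0P^0|\le\mathsf r,\qquad\|\mathsf r\|_2\lesssim\varepsilon.$$
Here we used (4.1) and $\Delta s=-n\kappa'(1+\kappa n)^{-3}$. Hence $(\mathcal L+\Lambda)(y\Psi_j)$ equals $q'(n)(\mathcal J+\Lambda)(by)$, up to an error
$$\lesssim\varepsilon^{1/2}|b|\big(|y''|+\varsigma|y'|+\varsigma^2|y|\big)+|by'|\,\mathsf r.$$
By (8.1), this error has $L^2$ norm $\lesssim\varepsilon^{1/2}\|k\|_2$. The same holds for $\xi(\Psi_0-b_0q')$.

*The boundary.* On $\partial B$, up to negligible terms, $\partial_r\Upsilon=y_0'(s)\,\partial_rs\,\Psi_0$, and $s_*-s\lesssim\varepsilon$. Since $y_0'(s_*)=0$, this is $\lesssim\varepsilon^{1/2}\|k\|_2$ on a set of length $O(L)$. The trace inequality completes the proof of (8.3).

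**Step 3: conclusion.** Let $g\in V'$ lie in class $l$. The operator $\mathcal L+\mathcal K$ differs from $\mathcal A$ by a potential of size $\lesssim\varepsilon$. So Lemma 4.2(a) gives a solution of
$$(\mathcal L+\mathcal K+\Lambda)\psi=g,\qquad\|\psi\|_V\lesssim\|g\|_{V'}.$$
Take $k=\chi\langle\psi\rangle$, so that $\mathcal Bk=\mathcal K\psi$. By (8.3),
$$\|(\mathcal L+\Lambda)(\psi+\Upsilon)+\xi\Psi_0-g\|_{V'}\le\tfrac12\|g\|_{V'}.$$

By iteration, $\mathcal L+\Lambda$ is onto in class $1$. In class $0$, it induces a surjection $V/\mathbb C\Psi_0\to V'/\mathbb C\Psi_0$. Both maps are Fredholm of index zero, so both are injective. This proves the proposition. ∎

## 9. Proof of Theorem B

Now fix $\varepsilon$, and let constants depend on it. We work in the rotating frame and write $\|\phi\|=\|m\phi\|_2$. By Proposition 8.1, there are $c_0>0$ and a bounded linear functional $\pi_0$ such that
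$$\|e^{-t\mathcal L}\phi-\pi_0(\phi)\Psi_0\|\le Ce^{-c_0t}\|\phi\|.\tag{9.1}$$

Apply Proposition 6.1 in setting (II), with any rotation of $u^*$ as reference. For small $\delta$, it has two consequences.

First, suppose that $D\le\delta$ on $[s-6,t]$, where $0\le t-s\le T$. By (2.1), the source in part (a) is $O(\delta^{9/8})$ in $V'$. The energy estimate and part (b) give
$$\|\Phi(t)-e^{-(t-s)\mathcal L}\Phi(s)\|\le C_T\delta^{9/8}.\tag{9.2}$$

Second, suppose that $D\le\delta$ on $[t-6,t]$. For $r\le r_0$, use part (c). For $r\ge r_0$, use part (b) and the local maximum estimate for $\phi$. This gives
$$\|D(t)\|_\infty\le\frac\delta4+C_2\sup_{[t-1,t]}\|\Phi\|.\tag{9.3}$$

If $D(0)\le\delta^2$, both estimates hold with the time intervals cut off at $0$.

**Contraction.** We claim that there are $K$ and $T$ with the following property for all small $\delta$. If $D\le\delta$ on $[s-6,s]$, then $D\le K\delta$ on $[s,s+T]$. Moreover, after rotating the reference by an angle $O(\delta)$, we have $D\le\delta/2$ on $[s+T-6,s+T]$.

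As long as $D\le K\delta$, (9.1) and (9.2) give $\|\Phi\|\le C\delta+C_T(K\delta)^{9/8}$. Then (9.3) gives
$$D\le K\delta/4+C\delta+C_T(K\delta)^{9/8}.$$
Choose $K$ large, independently of $T$, and then take $\delta$ small. The first assertion follows by continuity.

Now rotate the reference by the angle $-\pi_0(\Phi(s))=O(\delta)$. This changes $\Phi$ by $-\pi_0(\Phi(s))\Psi_0+O(\delta^2)$. For the new reference, $D\le K'\delta$ with $K'$ independent of $T$, and
$$\|\Phi(t)\|\le C\delta e^{-c_0(t-s)}+C_T\delta^{9/8}.$$
For large $T$ and small $\delta$, we get $C_2\|\Phi\|\le\delta/4$ on $[s+T/2,s+T]$. On that interval, (9.3) improves a bound $x$ for $D$ to $x/4+\delta/4$ every six time units. A fixed number of such steps gives $D\le\delta/2$. This proves the claim.

**Iteration.** Put $\delta^{(n)}=\max(2^{-n}\sqrt{3d},\eta')$, where $\eta'>0$ is small compared with $\eta$. We use Proposition 6.1 only with $\delta\in[\eta'/4,\delta_0]$. So a single condition on $\beta$ and on $|a-a^\lambda|$ suffices.

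Take the closest rotation of $u^*$ as the first reference. Then $D(0)\le(\delta^{(0)})^2$. If $d_0$ is small, the cut-off versions of (9.2) and (9.3), together with continuity, give $D\le\delta^{(0)}$ on $[0,6]$.

Now apply the claim repeatedly. On the $n$th interval of length $T$, the solution stays within $K\delta^{(n)}$ of a copy of $u^*$ rotating with speed $\omega$. The phases of consecutive copies differ by $O(\delta^{(n)})$. Interpolating these phases linearly defines $\Theta(t)$ and proves Theorem B. ∎

## References

1. W. K. Burton, N. Cabrera, F. C. Frank, The growth of crystals and the equilibrium structure of their surfaces, *Phil. Trans. Roy. Soc. A* 243 (1951).
2. X. Chen, Spectrum for the Allen–Cahn, Cahn–Hilliard, and phase-field equations for generic interfaces, *Comm. PDE* 19 (1994).
3. E. N. Dancer, Y. Du, Competing species equations with diffusion, large interactions, and jumping nonlinearities, *J. Differential Equations* 114 (1994).
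4. E. N. Dancer, K. Wang, Z. Zhang, Dynamics of strongly competing systems with many species, *Trans. Amer. Math. Soc.* 364 (2012).
5. M. del Pino, M. Kowalczyk, J. Wei, Concentration on curves for nonlinear Schrödinger equations, *Comm. Pure Appl. Math.* 60 (2007).
6. S.-I. Ei, R. Ikota, M. Mimura, Segregating partition problem in competition-diffusion systems, *Interfaces Free Bound.* 1 (1999).
7. N. Forcadel, C. Imbert, R. Monneau, Steady state and long time convergence of spirals moving by forced mean curvature motion, arXiv:1404.2002.
8. N. Li, A. Scheel, Anchored spirals in the driven curvature flow approximation, arXiv:2312.07809.
9. G. M. Lieberman, *Second Order Parabolic Differential Equations*, World Scientific, 1996.
10. Z. Li, S. Terracini, Rotating spirals for three-component competition systems, arXiv:2403.00609.
11. Z. Li, S. Terracini, Multiple positive solutions near segregated profiles in Lotka–Volterra competition systems with asymmetric interactions, arXiv:2611.33975.
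12. H. Murakawa, H. Ninomiya, Fast reaction limit of a three-component reaction–diffusion system, *J. Math. Anal. Appl.* 379 (2011).
13. A. Salort, S. Terracini, G. Verzini, A. Zilio, Rotating spirals in segregated reaction-diffusion systems, *Anal. PDE* (2025); arXiv:2202.10369.
14. B. Sandstede, A. Scheel, Spiral waves: linear and nonlinear theory, *Mem. Amer. Math. Soc.* (2023); arXiv:2002.10352.
15. G. Spadaro, G. Verzini, A. Zilio, Selection of the angular speed of rotating waves in segregated reaction-diffusion systems with asymmetric competition, arXiv:2606.28203.
16. S. Terracini, G. Verzini, A. Zilio, Spiraling asymptotic profiles of competition-diffusion systems, *Comm. Pure Appl. Math.* 72 (2019).
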